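\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Eigenfunctions on convex domains in higher dimensions]
{Maximum set and nodal set of eigenfunctions on convex domains in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare the first two Dirichlet eigenfunctions of a long convex domain in $\R^n$ with those of $-d^2/dx^2+V(x)$, where $V(x)$ is the lowest eigenvalue of the cross-section at $x$. This operator locates the maximum of the first eigenfunction and the nodal set of the second up to a multiple of the inradius, uniformly over all convex domains whose cross-sections have bounded eccentricity. For $n=2$ this is due to Jerison and to Grieser and Jerison. The main new tool is a sharp stability estimate for the Brunn--Minkowski inequality for the first eigenvalue. The location error has optimal order. For $n\geq8$ we show that the result on the maximum fails without the bound on the eccentricity, even if the error is measured against the diameter of the cross-sections.
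\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a bounded convex domain $\Omega\subset\R^n$, $n\geq3$, of diameter $N$, let $\lambda_1<\lambda_2\leq\dots$ be the Dirichlet eigenvalues and $u_1>0,u_2,\dots$ corresponding eigenfunctions. We ask where $u_1$ is largest and where $u_2$ vanishes. The errors should stay bounded as $N\to\infty$ and should not depend on any smoothness of $\partial\Omega$.

Write $\lambda(K)$ for the first Dirichlet eigenvalue of a convex domain $K$ in an affine subspace. For a unit vector $e$ set
\[
\Lambda(e)=\inf_t\lambda\big(\Omega\cap\{z\cdot e=t\}\big).
\]
This function is upper semicontinuous. We call $\Omega$ \emph{normalized} if the first coordinate vector maximizes $\Lambda$; this can be arranged by a rotation. Write $z=(x,y)\in\R\times\R^{n-1}$, let $I$ be the projection of $\Omega$ to the $x$-axis, and put
\[
\Omega_x=\{y:(x,y)\in\Omega\},\qquad V(x)=\lambda(\Omega_x),\qquad V_*=\inf_IV.
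\]
Let $\mu_j,\phi_j$ be the Dirichlet eigenvalues and eigenfunctions of
\[
H=-\frac{d^2}{dx^2}+V(x)\quad\text{on } I.
\]
The function $V$ is convex, $\phi_1>0$ has a single maximum point $x_1$, and $\phi_2$ has a single zero $x_2$. Following \cite{J1}, let $L$ be the largest number such that the interval $\{V\leq V_*+L^{-2}\}$ has length at least $L$.

\begin{theorem}\label{main}
Let $\Omega$ be normalized. Assume that it has inradius $1$ and lies in some circular cylinder of radius $R$. Then $L\geq cN^{1/3}$ and the following hold, with $c,C>0$ depending only on $n$ and $R$.
\begin{itemize}
\item[(a)] $|\lambda_j-\mu_j|\leq CL^{-3}$ for $j=1,2$.
\item[(b)] If $u_1$ attains its maximum at $(x,y)$, then $|x-x_1|\leq C$.
\item[(c)] For every second eigenfunction $u_2$ there is $x_0$ with $|x_0-x_2|\leq C$ such that all zeros of $u_2$ in $\Omega$ satisfy $|x-x_0|\leq C/L$.
\end{itemize}
\end{theorem}

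In the plane our normalization is the one by minimal width, $V=\pi^2/h^2$ with $h$ the height function, and the cylinder hypothesis is automatic. There the theorem is contained in \cite{J1,GJ1,GJ2}, and \cite{GJ1} has the better bound $C/N$ for the width of the nodal line. Grieser and Jerison showed in \cite{GJ3} that the bounded errors in the locations cannot be improved. Their examples give the same conclusion in every dimension; see Remark \ref{sharp}.

A new difficulty appears for $n\geq3$. An interval is determined by its eigenvalue up to translation, but a higher dimensional cross-section can change its shape while $V$ stays almost constant. Elementary convexity bounds the rate of change by $1/L$. That leads to an error $L^{-2}$ in (a), which is as large as $\mu_2-\mu_1$ and locates nothing. We show that the true rate is $O(L^{-2})$, by means of our second theorem.

Call a convex domain $K\subset\R^d$ \emph{smooth} if its boundary is $C^\infty$ with positive curvature. Let $h_K$ be its support function and $\psi_K$ its positive first eigenfunction, of $L^2$ norm one and extended by zero. Let $\sigma_K$ be the image of $|\nabla\psi_K|^2dS$ under the Gauss map $\partial K\to S^{d-1}$. This is the measure studied in \cite{J3}.

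\begin{theorem}\label{stab}
Let $K_0,K_1\subset\R^d$ be smooth convex domains of diameter at most $D$ and inradius at least $r$. Then there is $b\in\R^d$ with
\[
\int_{S^{d-1}}(h_{K_1}-h_{K_0}-b\cdot\nu)^2\,d(\sigma_{K_0}+\sigma_{K_1})(\nu)
\leq C\Big(\frac{\lambda(K_0)+\lambda(K_1)}2-\lambda\Big(\frac{K_0+K_1}2\Big)\Big),
\]
where $C$ depends only on $d$, $D$ and $r$.
\end{theorem}

That the right side is nonnegative is the Brunn--Minkowski inequality of Brascamp and Lieb \cite{BL}. The square on the left is optimal, since the right side is $O(\eps^2)$ for a smooth perturbation of size $\eps$.

One might expect Theorem \ref{main}(b) to hold for all convex domains, with $C$ proportional to $R$. In high dimensions this is false.

\begin{theorem}\label{counter}
Let $n\geq8$. For every $A$ there are $R>0$ and a normalized convex domain $\Omega\subset\R\times B_R$ such that $|x-x_1|>AR$ at every maximum point $(x,y)$ of $u_1$.
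\end{theorem}

We do not decide whether this can happen for $3\leq n\leq7$.

Theorem \ref{stab} is proved in Section \ref{secpert}, by differentiating $\lambda$ twice along a flow that transports $\psi^2$. In Section \ref{seccross} we deduce that the eigenfunctions of the cross-sections vary slowly; this is where the normalization is used. Sections \ref{secapprox} and \ref{secloc} contain the proof of Theorem \ref{main}. Their plan comes from \cite{J1,GJ1,GJ2}: project onto the lowest mode of the cross-section, and locate the nodal set by comparing eigenvalues on its two sides. Theorem \ref{counter} is proved in Section \ref{secex}.

We know of no earlier result that gives (b) or (c) uniformly for convex domains in a dimension $n\geq3$. Jerison \cite{J2} proved that the nodal set of a long convex domain meets the boundary. This property, conjectured by Payne in the plane, has now been obtained for all convex domains by Sun \cite{S} and for simply connected plane domains by Chen, Long and Zhang \cite{CLZ}; these works do not locate the nodal set. Beck \cite{B1,B2} used eigenvalues of cross-sections to study the length scales of $u_1$. For Schr\"odinger operators in the plane that model three dimensional domains, he proved the analogue of (a) for $j=1$ with error $L^{-2}$. The Neumann analogue of (c) is due to Choi, Jerison and Kim \cite{CJK}; there only the volumes of the cross-sections matter. For a fixed geometry shrinking to a curve see \cite{FS,FK,La}. Our proof of Theorem \ref{stab} is related to the transport and Reilly formula arguments for the volume in \cite{FMP,KM}. Its central computation is that of the second derivative of the Fisher information along a transport, for which compare \cite{CS}.

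\section{Perturbation of a convex body}\label{secpert}

In this section we prove Theorem \ref{stab}. Let $\cK$ be the class of convex domains in $\R^d$ of diameter at most $D$ and inradius at least $r$. It is closed under Minkowski means. Constants depend only on $d,D,r$, and $\|\cdot\|$ is the $L^2$ norm.

We use the following known facts. By \cite{BL}, $\psi_K$ is log-concave and the function $t\mapsto\lambda((1-t)K_0+tK_1)$ is convex. By \cite{AC}, the first two Dirichlet eigenvalues of $K\in\cK$ differ by at least $3\pi^2/D^2$. If a smooth $K$ moves with velocity $X$, Hadamard's formula says that
\[
\dot\lambda=-\int_{\partial K}(X\cdot\nu)|\nabla\psi|^2 ,
\]
or $\dot\lambda=-\int\dot h\,d\sigma$ in terms of support functions. Place the origin at the center of an inscribed ball. The fields $X=b$, $X=y$ and $X=(b\cdot y)b$ give $\dot\lambda=0$, $-2\lambda$ and $-2\|b\cdot\nabla\psi\|^2$. Since $\|b\cdot\nabla\psi\|\geq\pi|b|/D$, we get
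\begin{equation}\label{sigma}
\int\nu\,d\sigma=0,\qquad \sigma(S^{d-1})\leq C,\qquad \int|b\cdot\nu|\,d\sigma\geq c|b|.
\end{equation}
Convexity of $\lambda$ gives, for smooth $K$ and (by approximation) any bounded convex $K'$,
\begin{equation}\label{mink}
\lambda(K')\geq\lambda(K)-\int(h_{K'}-h_K)\,d\sigma_K .
\end{equation}
Finally, on any convex domain $K$, for $G\in H^1_0(K)$ and bounded $\lambda\geq 0$,
\begin{equation}\label{ell}
\sup_{K\cap B(z,1)}(|G|+|\nabla G|)\leq C\|G\|_{L^2(K\cap B(z,2))}+C\sup_{K\cap B(z,2)}|(\Delta+\lambda)G| .
\end{equation}
This follows from the local bound for subsolutions, barriers in supporting half-spaces and the interior gradient estimate.

The main step is the following infinitesimal statement.

\begin{proposition}\label{var}
Let $K_t\in\cK$ be smooth domains that depend smoothly on $t$, with support functions $h_t(\nu)$ concave in $t$. Then at every $t$
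\[
\|\dot\psi\|\leq C\|\dot h\|_{L^2(\sigma)},\qquad
\min_{b\in\R^d}\|\dot h-b\cdot\nu\|^2_{L^2(\sigma)}\leq C\ddot\lambda .
\]
\end{proposition}

\begin{lemma}\label{rellich}
If $K\in\cK$ is smooth and $f\in H^2\cap H^1_0(K)$ is orthogonal to $\psi$, then
$\|\partial_\nu f\|_{L^2(\partial K)}\leq C\|(\Delta+\lambda)f\|$, where $\lambda=\lambda(K)$.
\end{lemma}

\begin{proof}
By the spectral gap, $\|f\|$ is bounded by the right side, and hence so are $\|\Delta f\|$ and $\|\nabla f\|$. Now use $y\cdot\nu\geq r$ in Rellich's identity
\[
\int_{\partial K}(\partial_\nu f)^2\,y\cdot\nu=\int_K 2(y\cdot\nabla f)\Delta f+(2-d)|\nabla f|^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{var}]
The function $\dot\psi$ is smooth on $\overline K_t$ and orthogonal to $\psi$. It solves $(\Delta+\lambda)\dot\psi=-\dot\lambda\psi$ and equals $\dot h|\nabla\psi|$ on the boundary. Let $f$ solve
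\[
(\Delta+\lambda)f=-2\dot\psi,\qquad f_{|\partial K_t}=0,\qquad f\perp\psi .
\]
Green's formula gives $-2\|\dot\psi\|^2=\int_{\partial K_t}\dot\psi\,\partial_\nu f$, so the first estimate follows from Lemma \ref{rellich}.

By Hopf's lemma, $v=\nabla(f/\psi)$ is smooth up to the boundary, jointly in $t$ and $y$. The equation for $f$ reads
\[
\psi\dv v+2v\cdot\nabla\psi=-2\dot\psi .
\]
Thus $v\cdot\nu=\dot h$ on the boundary, and $\partial_t\psi^2+\dv(\psi^2v)=0$. So the flow $\Phi_t$ of $v$ maps $\overline K_0$ onto $\overline K_t$ and carries $\psi_0^2\,dy$ to $\psi_t^2\,dy$.

We compute at $t=0$. For a smooth map $\Phi$ close to the identity let $J=\det D\Phi$, and let $\cE(\Phi)$ be the Dirichlet integral of $(\psi J^{-1/2})\circ\Phi^{-1}$. That is,
\[
\cE(\Phi)=\int_{K_0}\big|(D\Phi)^{-T}\big(\nabla\psi-\tfrac12\psi\nabla\log J\big)\big|^2 .
\]
Then $\lambda(K_t)=\cE(\Phi_t)$. With $w=\ddot\Phi_0$, and derivatives of $\cE$ taken at the identity,
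\[
\ddot\lambda=\cE''(v,v)+\cE'(w).
\]
We have $\cE(\Phi)\geq\lambda(\Phi(K_0))$, with equality at the identity. Hence
$\cE'(w)=-\int_{\partial K_0}(w\cdot\nu)|\nabla\psi|^2$ by Hadamard's formula. For $y\in\partial K_0$, concavity of $h_t$ implies $\frac12(\Phi_t(y)+\Phi_{-t}(y))\in\overline K_0$. So $w\cdot\nu\leq0$ and $\cE'(w)\geq0$.

Let $A=Dv$, a symmetric matrix, and $\tau=\operatorname{tr}A$. For $\Phi=\mathrm{id}+tv$ we have $\log J=t\tau-\frac12t^2|A|^2+O(t^3)$. The coefficient of $t^2$ in $\cE(\Phi)$ is therefore
\[
\tfrac12\cE''(v,v)=\int\big|A\nabla\psi+\tfrac12\psi\nabla\tau\big|^2
+\int 2|A\nabla\psi|^2+\psi\nabla\psi\cdot\big(A\nabla\tau+\tfrac12\nabla|A|^2\big).
\]
As $v$ is a gradient, $A\nabla\tau+\frac12\nabla|A|^2=\dv(A^2)$. After an integration by parts the second integral becomes
\[
\int|A\nabla\psi|^2-\psi\operatorname{tr}(A^2D^2\psi)=-\int\psi^2\operatorname{tr}\big(A\,(D^2\log\psi)\,A\big)\geq0 .
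\]
In the first integral, the $i$th component of $2A\nabla\psi+\psi\nabla\tau$ is $(\Delta+\lambda)(\psi v_i)$. Thus
\[
\ddot\lambda\geq\frac12\sum_i\|(\Delta+\lambda)(\psi v_i)\|^2 .
\]
Set $b=\int v\psi^2$ and apply Lemma \ref{rellich} to $\psi(v_i-b_i)$. We obtain
$\int_{\partial K_0}|v-b|^2|\nabla\psi|^2\leq C\ddot\lambda$. Since $v\cdot\nu=\dot h$, this proves the second estimate.
\end{proof}

To compare the measures $\sigma$ we need a form of the boundary Harnack principle. It will be used again for the nodal set.

\begin{lemma}\label{barrier}
Let $M\geq1$, and let $K$ be a bounded convex domain containing $B_{1/M}$. Let $v>0$ be a first eigenfunction of $K$, with $\lambda(K)\leq M$ and $v(0)\geq1/M$. Let $G\in C(\overline K)$ vanish on $\partial K$. Suppose that at the points of $K\cap B_M$ where $G>0$, the function $G$ is $C^2$ and
\[
G\leq1,\qquad \Delta G\geq-M(G+v+|\nabla v|).
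\]
Then $G\leq Cv$ on $K\cap B_{M/2}$, with $C$ depending only on $M$ and the dimension.
\end{lemma}

\begin{proof}
For $z\in K\cap B_M$ and $0<s\leq1$, the ball of radius $s/M$ about $(1-s)z$ lies in $K$. A Harnack chain gives, for some $p\geq1$,
\begin{equation}\label{chain}
v((1-s)z)\geq cs^p .
\end{equation}
Let $T=-z\cdot\nabla\log v$, and consider a point where $v$ is small. Log-concavity gives $sT\geq\log\big(v((1-s)z)/v(z)\big)$. Choosing $s$ with $cs^p=3v(z)$, we get $T\geq cv^{-1/p}$. Log-concavity also gives $(q-z)\cdot\nabla\log v(z)\geq0$ for $|q|\leq1/(2M)$, since $v(q)\geq c$. Hence $|\nabla v|\leq2MTv$.

Put $w=M^2-|z|^2$, $\Phi=vw^{-p}$ and $U=\{z\in K\cap B_M:\Phi<\delta\}$. In $U$ we have $T\geq c\delta^{-1/p}/w$ and
\[
\Delta\Phi\leq v\big(Cw^{-p-2}-4p\,Tw^{-p-1}\big).
\]
So for small $\delta$ we have $-\Delta\Phi-M\Phi\geq vTw^{-p-1}\geq c(v+|\nabla v|)$ in $U$. By \eqref{chain}, $|U|\leq C\delta^{1/p}$. By the Faber--Krahn inequality we can fix $\delta$ so that the first Dirichlet eigenvalue of $U$ exceeds $M$.

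Let $E=G-A\Phi$, with $A\geq1/\delta$ a large constant. Then $\{E>0\}\subset U$, and $\Delta E\geq-ME$ on this set. For $\eps>0$ the set $\{E>\eps\}$ is relatively compact in $K\cap B_M$. Testing with $(E-\eps)_+$ and letting $\eps\to0$ gives $E_+\in H^1_0(U)$ and $\|\nabla E_+\|^2\leq M\|E_+\|^2$. Therefore $E\leq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stab}]
Let $K_t=(1-t)K_0+tK_1$, so that $\dot h=h_1-h_0$. The bracket on the right side of the theorem equals $\frac12\int_0^1\min(t,1-t)\ddot\lambda\,dt$. Choose $t\in[\frac14,\frac34]$ at which $\ddot\lambda$ is at most $16$ times this number. By Proposition \ref{var} it is enough to show $\sigma_0+\sigma_1\leq C\sigma_t$.

Fix $\nu$, and let $y_t$ denote the point of $\partial K_t$ with normal $\nu$. The set $K'=(1-t)K_0+ty_1$ lies in $K_t$ and touches its boundary at $y_t$. Apply Lemma \ref{barrier} with $v=\psi_t$ and $G=c\psi_{K'}$, placing the origin at a maximum point of $\psi_t$. By \eqref{ell} this point is at distance at least $c$ from $\partial K_t$. We get $\psi_{K'}\leq C\psi_t$, and so $|\nabla\psi_0(y_0)|\leq C|\nabla\psi_t(y_t)|$. The density of $\sigma_t$ at $\nu$ is $|\nabla\psi_t(y_t)|^2\det(D^2h_t|_{\nu^\perp})$, and $D^2h_t\geq\frac14D^2h_0\geq0$. Hence $\sigma_0\leq C\sigma_t$. The same argument applies to $\sigma_1$.
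\end{proof}

\section{Eigenfunctions on the cross-sections}\label{seccross}

From here to the end of Section \ref{secloc}, $\Omega$ is as in Theorem \ref{main}, $d=n-1$, and constants depend only on $n$ and $R$. We write $\psi_x,h_x,\sigma_x$ for the data of $\Omega_x$, and a dot for $\partial_x$. Define a local length scale by
\[
\ell(x)=\sup\big\{s>0:\ (x-s,x+s)\subset\{V\leq V_*+s^{-2}\}\big\},
\]
with $\ell(x)=0$ if there is no such $s$. The function $\ell$ is $1$-Lipschitz, $\ell\leq L$, and the sets $\{\ell\geq s\}$ are intervals. The aim of this section is:

\begin{proposition}\label{slow}
The map $x\mapsto\psi_x\in L^2(\R^d)$ is locally Lipschitz on $\{\ell>1\}$, and
$\|\dot\psi_x\|\leq C\ell(x)^{-2}$ almost everywhere on this set.
\end{proposition}

We first relate the normalized axis to the given cylinder.

\begin{lemma}\label{axis}
Suppose that a bounded convex domain lies in $\R\times B_R$ and contains a cylinder $(t,t+\tau)\times S$. If $e$ makes the angle $\vartheta\in[0,\pi/2]$ with the $x$-axis, then
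\[
\Lambda(e)\leq\lambda(S)-\frac{\pi^2}{4R^2}\sin^2\vartheta+\frac{\pi^2}{\tau^2}.
\]
The last term can be omitted if $2R\tan\vartheta<\tau$.
\end{lemma}

\begin{proof}
Let $\|u_1\|=1$. Slicing orthogonally to $e$ gives
$\Lambda(e)+\|\partial_eu_1\|^2\leq\lambda_1\leq\lambda(S)+\pi^2/\tau^2$. Chords parallel to $e$ have length at most $2R/\sin\vartheta$, which proves the first claim. If $2R\tan\vartheta<\tau$, some hyperplane orthogonal to $e$ crosses the cylinder without meeting its ends. In the coordinate $y\in S$, the Dirichlet integrand on this oblique section is $|\nabla f|^2-\sin^2\vartheta\,(\theta\cdot\nabla f)^2$ for a unit vector $\theta$. Take $f=\psi_S$.
\end{proof}

\begin{lemma}\label{cyl}
After a translation, $\Omega\subset\R\times B_C$. Moreover $L\geq cN^{1/3}$.
\end{lemma}

\begin{proof}
Use at first coordinates in which the given cylinder is $\R\times B_R$, and define $V_*$ in these coordinates. Then $V_*\leq C$. Given $0<\tau\leq cN$, choose a section $S_0$ with $\lambda(S_0)\leq V_*+\tau/N$. It has inradius at least $c$, and $\Omega$ has a point whose $x$-distance from $S_0$ is at least $cN$. By convexity, $\Omega$ contains a straight cylinder of length $\tau$ whose base $S$ is obtained by shrinking $S_0$ by the factor $1-C\tau/N$ about the center of an inscribed ball. Thus
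\begin{equation}\label{cone}
\lambda(S)\leq V_*+C\tau/N .
\end{equation}
Let $e$ maximize $\Lambda$, so that $\Lambda(e)\geq V_*$. For large $N$, Lemma \ref{axis} with $\tau=N^{1/3}$ gives $\vartheta\leq CN^{-1/3}$. With $\tau=3R\tan\vartheta$ it then gives $\vartheta\leq C/N$. This proves the first claim, which is trivial for bounded $N$. The second follows from \eqref{cone} in the normalized coordinates, with $\tau=cN^{1/3}$.
\end{proof}

We enlarge $R$ so that $\Omega\subset\R\times B_R$. All sections with $V\leq V_*+C$ then belong to the class $\cK$ with $D=2R$ and $r=c$.

\begin{proof}[Proof of Proposition \ref{slow}]
Let $\Omega'$ be smooth with $(1-\delta)\Omega\subset\Omega'\subset\Omega$, the dilation being about an interior point. As $\delta\to0$, the corresponding functions $\Lambda$, $V$ and $\psi_x$ converge to those of $\Omega$: uniformly, locally uniformly and in $L^2$, respectively. So it suffices to prove the estimate for $\Omega'$, for $x$ in a fixed compact subset of $\{\ell>1\}$ and small $\delta$. We keep $L$ and $\ell$ from $\Omega$ and drop the prime. We then have
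\begin{equation}\label{almost}
\Lambda(e)\leq V_*+L^{-4}\quad\text{for all }e.
\end{equation}
Also $V\leq V_*+2\ell(x)^{-2}$ within distance $\ell(x)/2$ of $x$, and $V\leq V_*+2L^{-2}$ on some interval $[p-L/4,p+L/4]$.

\emph{Step 1: the sections are close to translates.} For $\xi<\xi'$ put
$\beta[\xi,\xi']=(h_{\xi'}-h_\xi)/(\xi'-\xi)$. Let $b[\xi,\xi']$ minimize the norm in \eqref{chord} below. For $s\geq1/8$, call $[\xi,\xi']$ \emph{$s$-good} if $\xi'-\xi\geq s$ and $V\leq V_*+s^{-2}$ at both ends. The Minkowski mean of $\Omega_\xi$ and $\Omega_{\xi'}$ lies in the middle section, so its eigenvalue is at least $V_*$. For an $s$-good interval, Theorem \ref{stab} therefore gives
\begin{equation}\label{chord}
\big\|\beta[\xi,\xi']-b[\xi,\xi']\cdot\nu\big\|_{L^2(\sigma_\xi+\sigma_{\xi'})}\leq Cs^{-2}.
\end{equation}
Suppose that $[\xi,\xi']$ and $[\xi',\xi'']$ are both $s$-good. Since $h_x$ is concave in $x$, we have $\beta[\xi,\xi']\geq\beta[\xi',\xi'']$. So the negative part of $(b[\xi,\xi']-b[\xi',\xi''])\cdot\nu$ has norm at most $Cs^{-2}$ in $L^1(\sigma_{\xi'})$. By \eqref{sigma},
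\begin{equation}\label{link}
\big|b[\xi,\xi']-b[\xi',\xi'']\big|\leq Cs^{-2}.
\end{equation}

Let $q=p+L/8$ and $b=b[p-L/8,q]$. As $|h_x|\leq R$, we get $|b|\leq C/L$ from \eqref{chord} and \eqref{sigma}. Suppose $x\leq p$; the other case is symmetric. With $s=\ell(x)/8$, the intervals
\[
[x-s,x],\qquad[x,q],\qquad[q,p+L/4],\qquad[p-L/8,q]
\]
are $s$-good, and each shares with the next an endpoint to which \eqref{link} applies. Since $\beta[x,q]\leq\dot h_x\leq\beta[x-s,x]$, we conclude that
\begin{equation}\label{tilt}
\|\dot h_x-b\cdot\nu\|_{L^2(\sigma_x)}\leq C\ell(x)^{-2}.
\end{equation}

\emph{Step 2: $|b|\leq CL^{-2}$.} As the domain is smooth, $V$ attains its minimum at an interior point. We take this point to be $0$ and assume by symmetry that $0\leq p$. Let $\gamma=\dot h_0-b\cdot\nu$. By Hadamard's formula and \eqref{sigma}, $\int\gamma\,d\sigma_0=0$. Also $\dot h_0\geq\beta[0,q]$, and $[0,q]$ is $L/8$-good. So \eqref{chord} and \eqref{link} bound the negative part of $\gamma$, and we get
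\[
\int|\gamma|\,d\sigma_0\leq CL^{-2}.
\]
Consider a section $\Omega\cap\{x+b\cdot y=t\}$, and let $S'$ be its image under $(x,y)\mapsto y'=y-xb$. On the section, $|x-t|\leq R|b|$ and $y\cdot\nu\leq h_0+x\dot h_0$. Hence
\[
h_{S'}\leq h_0+t\gamma+R|b||\gamma|,
\]
and \eqref{mink} gives $\lambda(S')\geq V_*-C|b|L^{-2}$. In the coordinate $y'$ the Dirichlet integrand on the section is $|\nabla f|^2+(b\cdot\nabla f)^2$, and $S'$ has bounded diameter. So for $e$ parallel to $(1,b)$,
\[
\Lambda(e)\geq V_*-C|b|L^{-2}+c|b|^2 .
\]
Together with \eqref{almost} this gives $|b|\leq CL^{-2}$.

Now \eqref{tilt} yields $\|\dot h_x\|_{L^2(\sigma_x)}\leq C\ell(x)^{-2}$, and the first estimate of Proposition \ref{var} finishes the proof.
\end{proof}

\section{Approximation of eigenvalues and eigenfunctions}\label{secapprox}

If $L$ is bounded then so is $N$, and Theorem \ref{main} is trivial. We therefore assume that $L$ is large. All eigenfunctions on $\Omega$, on $I$ and on subintervals of $I$ are scaled to have $L^2$ norm $\sqrt L$, and are extended by zero. From now on $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to the variable $y$.

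For $w\in H^1_0(\Omega)$ the function $\rho(x)=\|w(x,\cdot)\|$ satisfies $|\rho'|\leq\|\partial_xw\|$ and $V\rho^2\leq\|\nabla_yw\|^2$. Thus
\begin{equation}\label{slice}
\int_I\rho'^2+V\rho^2\leq\int_\Omega|\nabla w|^2,
\end{equation}
and in particular $\mu_1\leq\lambda_1$. If $w$ is an eigenfunction with eigenvalue $\lambda$, test its equation with $\zeta(x)w/\sqrt{\rho^2+\delta}$ and let $\delta\to0$. The same two inequalities show that $f=\rho$ satisfies Carleman's inequality
\begin{equation}\label{sub}
\int_I\zeta'f'+(V-\lambda)\zeta f\leq0\quad\text{for all }\zeta\geq0\text{ in }H^1(\R).
\end{equation}
The same computation applies to $f=|\phi|$, where $\phi$ is a Dirichlet eigenfunction of $H$ on $I$ or on a subinterval.

\subsection{The ordinary differential operator}

Call $f\in H^1_0(I)$ \emph{admissible} if $f\geq0$, $\int f^2=L$, and \eqref{sub} holds with some $\lambda\leq V_*+50L^{-2}$. By the definition of $L$,
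\[
\mu_2\leq V_*+(4\pi^2+1)L^{-2}\leq V_*+41L^{-2}.
\]
So $\phi_1$ and $|\phi_2|$ are admissible.

\begin{lemma}\label{adm}
If $f$ is admissible, then $f\leq C$ and $|f'|\leq C/L$. For every $s>0$,
\[
\sup_{\{\ell<s\}}f\leq Cs/L,\qquad\int_{\{\ell<s\}}f^2\leq Cs^3/L^2 .
\]
\end{lemma}

\begin{proof}
Taking $\zeta=f$ gives $\int f'^2\leq C/L$, and so $f\leq C$. Then $f''\geq-CL^{-2}$ on $\R$, which implies $|f'|\leq C/L$. For the remaining claims we may assume $s\leq L/10$. Let $\alpha<\alpha'$ be the endpoints of $\{V\leq V_*+s^{-2}\}$. Then $\ell\geq s$ on $[\alpha+s,\alpha'-s]$. On $(-\infty,\alpha)$ we have $f''\geq f/(2s^2)$. Hence $\int_{-\infty}^\alpha f\leq Cs^2/L$, and $f^2\leq2\sup|f'|\int_{-\infty}^\alpha f\leq Cs^2/L^2$ on that half-line. The bound on $f'$ extends these estimates to $(-\infty,\alpha+s)$. The right end is treated in the same way.
\end{proof}

Let $J_\eps=\{\ell\geq\eps L\}$. This is an interval, and its $\eps L/2$-neighborhood lies in $J_{\eps/2}$. Since $V$ is convex, we have, with constants depending on $\eps$,
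\begin{equation}\label{core}
|J_\eps|\leq CL,\qquad 0\leq V-V_*\leq CL^{-2}\ \text{ and }\ |V'|\leq CL^{-3}\ \text{ on }J_\eps .
\end{equation}
By Lemma \ref{adm} we can fix $\eps_0$ such that $\int_{J_{\eps_0}}f^2\geq L/2$ for every admissible $f$. In particular $f\geq c$ somewhere in $J_{\eps_0}$. Below, $\eps\leq\eps_0$ is fixed and constants may depend on it. By \eqref{core} and Harnack's inequality, $\phi_1\geq c$ on $J_\eps$.

Let $\mu^-(t)$ and $\mu^+(t)$ be the first Dirichlet eigenvalues of $H$ on $I\cap\{x<t\}$ and $I\cap\{x>t\}$. They are monotone in $t$, and $\mu^\pm(x_2)=\mu_2$.

\begin{lemma}\label{ode}
\mbox{}
\begin{enumerate}
\item $\ell(x_1)\geq cL$, and $\phi_1''(x)\leq-cL^{-2}$ for $|x-x_1|\leq cL$.
\item $cL^{-3}\leq\pm\frac{d}{dt}\mu^\pm(t)\leq CL^{-3}$ for $|t-x_2|\leq cL$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $\phi_1(x_1)\geq c$, Lemma \ref{adm} gives $\ell(x_1)\geq cL$. Put $\kappa^2=(\mu_1-V(x_1))_+$. By convexity, $V\geq V(x_1)$ on one side of $x_1$. On that side $\phi_1''\geq-\kappa^2\phi_1(x_1)$, so $\phi_1\geq\frac12\phi_1(x_1)$ on an interval of length $1/\kappa$. As $\int\phi_1^2=L$, we get $\kappa\geq c/L$. By \eqref{core}, $V-\mu_1\leq-cL^{-2}$ for $|x-x_1|\leq cL$, and the claim follows.

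(2) The restrictions of $|\phi_2|$ to the two sides of $x_2$ are multiples of admissible functions. So both sides meet $J_{\eps_0}$, and $x_2\in J_{\eps_0}$. Suppose $|t-x_2|\leq\eps_0L/2$ and $\mu^-(t)\leq V_*+50L^{-2}$. The corresponding eigenfunction $f$ is admissible, and $-\frac d{dt}\mu^-=f'(t)^2/L$. We have $|f'(t)|\leq C/L$ by Lemma \ref{adm}. Since $f(t)=0$ and $f\geq c$ somewhere in $J_{\eps_0}$, Gronwall's inequality and \eqref{core} give $|f'(t)|\geq c/L$. The upper bound on the derivative shows that the assumption on $\mu^-(t)$ persists for $|t-x_2|\leq cL$. The proof for $\mu^+$ is the same.
\end{proof}

\subsection{Upper bounds for the eigenvalues}

\begin{proposition}\label{upper}
$\lambda_j\leq\mu_j+CL^{-3}$ for $j=1,2$.
\end{proposition}

\begin{proof}
Let $\chi=\min(1,(\ell-2)_+)$ and $\phi=c_1\phi_1+c_2\phi_2$, where $c_1^2+c_2^2=1$. By Proposition \ref{slow}, $\Psi=\chi(x)\phi(x)\psi_x(y)$ belongs to $H^1_0(\Omega)$. Since $\langle\psi_x,\dot\psi_x\rangle=0$,
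\[
\int_\Omega|\nabla\Psi|^2-\mu_2\Psi^2
=\int\chi^2\phi^2\|\dot\psi_x\|^2+\int\chi'^2\phi^2-(\mu_2-\mu_1)\,c_1\!\int\chi^2\phi\,\phi_1 .
\]
Split the first integral according to $2^k\leq\ell<2^{k+1}$. By Proposition \ref{slow} and Lemma \ref{adm}, it is at most $C\sum_{k\geq1}2^{-4k}2^{3k}L^{-2}\leq CL^{-2}$. Lemma \ref{adm} with $s=4$ gives
\[
\int\chi'^2\phi^2\leq CL^{-2},\qquad c_1\!\int\chi^2\phi\,\phi_1=c_1^2L+O(L^{-2}),\qquad\int_\Omega\Psi^2\geq L/2 .
\]
The min-max principle proves the claim for $j=2$. For $j=1$ take $\phi=\phi_1$ and replace $\mu_2$ by $\mu_1$.
\end{proof}

It follows that $\rho_j=\|u_j(x,\cdot)\|$ is admissible for $j=1,2$. By \eqref{ell} we have $|u_j|+|\nabla u_j|\leq C$ in $\Omega$.

Let $0\leq\eta\leq1$ be Lipschitz. Take $f=\rho_1$ and $\zeta=\eta\phi_1$ in \eqref{sub}, and subtract the equation for $\phi_1$ tested with $\eta\rho_1$. This gives
$\int\eta'(\phi_1\rho_1'-\rho_1\phi_1')\leq(\lambda_1-\mu_1)\int\rho_1\phi_1$. Letting $\eta$ tend to an increasing or a decreasing step function, we find
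\begin{equation}\label{wr}
|\phi_1\rho_1'-\rho_1\phi_1'|\leq(\lambda_1-\mu_1)\int\rho_1\phi_1\quad\text{almost everywhere}.
\end{equation}
The right side is at most $CL^{-2}$. Since $\phi_1\geq c$ on $J_\eps$ and $\rho_1\geq c$ somewhere in $J_\eps$, we obtain
\begin{equation}\label{ratio}
|(\rho_1/\phi_1)'|\leq CL^{-2},\qquad c\leq\rho_1/\phi_1\leq C\qquad\text{on }J_\eps .
\end{equation}

\subsection{Closeness to a product}

Set $a_j(x)=\langle u_j,\psi_x\rangle$ and $q_j(x)=\langle\partial_xu_j,\psi_x\rangle$.

\begin{proposition}\label{local}
Fix $\eps$ and $M$. For large $L$, $j=1,2$ and $x_0\in J_\eps$ the following hold, with constants that may depend on $\eps$ and $M$.
\begin{enumerate}
\item The function
\[
E_j=u_j-\big(a_j(x_0)+q_j(x_0)(x-x_0)\big)\psi_{x_0}(y)
\]
has $L^2$ norm at most $CL^{-2}$ on the slab $\{|x-x_0|<M\}$.
\item $|q_j(x_0)|\leq C/L$ and $|a_j(x_0)|+L|q_j(x_0)|\geq c$.
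\item $a_1(x_0)\geq c$ and $q_1(x_0)=\dfrac{\rho_1(x_0)}{\phi_1(x_0)}\,\phi_1'(x_0)+O(L^{-2})$.
\end{enumerate}
\end{proposition}

\begin{proof}
We drop the index $j$. On $J_{\eps/2}$ we have $\|\dot\psi_x\|\leq CL^{-2}$ and $|V-\lambda|\leq CL^{-2}$. Testing the equation for $u$ with $\zeta(x)\psi_x$ shows that $q$ is absolutely continuous there, and
\begin{equation}\label{sys}
a'=q+\langle u,\dot\psi_x\rangle,\qquad q'=(V-\lambda)a+\langle\partial_xu,\dot\psi_x\rangle .
\end{equation}
Note that $|a|\leq\rho\leq C$ and $\int q^2\leq\int\|\partial_xu\|^2\leq(\lambda-V_*)L\leq C/L$. Therefore
\begin{equation}\label{err}
|\langle u,\dot\psi_x\rangle|\leq CL^{-2},\qquad\int_{J_{\eps/2}}|\langle\partial_xu,\dot\psi_x\rangle|\leq CL^{-2}.
\end{equation}
So the variation of $q$ on $J_{\eps/2}$ is at most $C/L$, and thus $|q|\leq C/L$ there. For $|x-x_0|<M$ we also get
\begin{equation}\label{affine}
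a(x)=a(x_0)+q(x_0)(x-x_0)+O(L^{-2}).
\end{equation}

Next we estimate $r=u-a\psi_x$. It is orthogonal to $\psi_x$, so the spectral gap gives $\|\nabla_yr\|^2-\lambda\|r\|^2\geq4\kappa^2\|r\|^2$ for a constant $\kappa>0$. Let
\[
\omega(x)=\big(e^{-\kappa|x-x_0|}-\delta\big)_+,\qquad\delta=e^{-\kappa\eps L/2}.
\]
Then $\omega$ is supported in $J_{\eps/2}$ and $|\omega'|\leq\kappa(\omega+\delta)$. Testing the equation for $u$ with $\omega^2r$ gives
\[
\int\|\partial_x(\omega r)\|^2-\omega'^2\|r\|^2+\omega^2\big(\|\nabla_yr\|^2-\lambda\|r\|^2\big)
=-\int\big\langle a'\psi_x+a\dot\psi_x,\partial_x(\omega^2r)\big\rangle .
\]
The left side is at least $\int\big(\|\partial_x(\omega r)\|^2+2\kappa^2\omega^2\|r\|^2\big)-C\delta^2L$. Since $\langle\psi_x,\partial_x(\omega^2r)\rangle=-\omega^2\langle\dot\psi_x,r\rangle$, the right side is at most
\[
CL^{-2}\int\omega\,\big(\|\partial_x(\omega r)\|+\omega\|r\|+\delta\|r\|\big).
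\]
By the Cauchy--Schwarz inequality, $\int\omega^2\|r\|^2\leq CL^{-4}$. Hence
\begin{equation}\label{rem}
\int_{|x-x_0|<M}\|r\|^2\leq CL^{-4},\qquad\int_{J_\eps}\|r\|^2\leq CL^{-3}.
\end{equation}
Now (1) follows from \eqref{affine}, \eqref{rem} and $\|\psi_x-\psi_{x_0}\|\leq CL^{-2}$.

By \eqref{rem}, $\int_{J_{\eps_0}}a^2\geq L/3$, so $|a|\geq c$ somewhere in $J_\eps$. By \eqref{sys} and \eqref{err}, the vector $(a,Lq)$ solves a linear system with coefficients $O(1/L)$ and a right side of $L^1$ norm $O(1/L)$. Gronwall's inequality gives the lower bound in (2).

For $j=1$ we have $0\leq\rho_1-a_1\leq\|r\|$. So $\rho_1$ is within $CL^{-2}$ of the affine function in \eqref{affine}, in $L^2(|x-x_0|<M)$. By \eqref{ratio} and $|\phi_1''|\leq CL^{-2}$, it is also within $CL^{-2}$ of
\[
\frac{\rho_1(x_0)}{\phi_1(x_0)}\big(\phi_1(x_0)+\phi_1'(x_0)(x-x_0)\big).
\]
Comparing coefficients gives (3).
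\end{proof}

\section{Maximum set and nodal set}\label{secloc}

We now complete the proof of Theorem \ref{main}. Part (a) for $j=1$ follows from \eqref{slice} and Proposition \ref{upper}.

\begin{proof}[Proof of Theorem \ref{main}(b)]
Let $x_0=x_1+t$ with $0<t\leq cL$. By Lemma \ref{ode}(1), $x_0\in J_\eps$ for a fixed $\eps$, and $\phi_1'(x_0)\leq-ctL^{-2}$. Proposition \ref{local}(3) gives
\[
q_1(x_0)\leq(C-ct)L^{-2}.
\]
Let $z_0=(x_0,y_0)$ be a maximum point of $u_1$ on the section at $x_0$. Then $u_1(z_0)\geq c$ by \eqref{ratio}. As $|\nabla u_1|\leq C$, the ball $B(z_0,c)$ lies in $\Omega$, and $\psi_{x_0}(y_0)\geq c$ by Harnack's inequality. In this ball
\[
|(\Delta+\lambda_1)E_1|\leq C|\lambda_1-V(x_0)|\leq CL^{-2}.
\]
Proposition \ref{local}(1) and the interior gradient estimate now give
\[
\partial_xu_1(z_0)=q_1(x_0)\psi_{x_0}(y_0)+O(L^{-2}).
\]
This is negative if $t$ is a sufficiently large constant. Since $\nabla_yu_1(z_0)=0$ and $u_1$ is log-concave, $u_1<u_1(z_0)$ for $x>x_0$. The argument on the left of $x_1$ is symmetric.
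\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(c), and of (a) for $j=2$]
We first show that $a_2$ has a zero in $J_\eps$ if $\eps$ is small. By Lemma \ref{adm} and \eqref{rem},
\[
0=\int_\Omega u_1u_2=\int_{J_\eps}a_1a_2+O(\eps^3L)+O_\eps(L^{-3}),
\]
where the constant in $O(\eps^3L)$ does not depend on $\eps$. On $J_{\eps_0}$ we have $a_1\geq c$, $|a_2|\leq C$ and $\int a_2^2\geq L/3$. If $a_2$ had no zero in $J_\eps$, then $|\int_{J_\eps}a_1a_2|\geq cL$, with $c$ independent of $\eps$. This is impossible for a small fixed $\eps$ and large $L$.

So let $a_2(x_0)=0$ with $x_0\in J_\eps$, and put $k=q_2(x_0)/a_1(x_0)$. By Proposition \ref{local}, $c/L\leq|k|\leq C/L$. After changing the sign of $u_2$ we may assume $k>0$. Consider
\[
G=u_2-k(x-x_0)u_1
\]
on a slab $\{|x-x_0|<M\}$ of fixed width. By Proposition \ref{local} its $L^2$ norm there is at most $CL^{-2}$. It satisfies
\[
(\Delta+\lambda_2)G=-2k\,\partial_xu_1-k(\lambda_2-\lambda_1)(x-x_0)u_1 .
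\]
By \eqref{ratio} there are points $z_\pm=(x_0\pm\eps L/2,y_\pm)$ with $u_1(z_\pm)\geq c$. Log-concavity gives $(z_\pm-z)\cdot\nabla\log u_1(z)\geq-C$. In the slab this implies $|\partial_xu_1|\leq CL^{-1}(u_1+|\nabla u_1|)$, and so
\[
|(\Delta+\lambda_2)G|\leq CL^{-2}(u_1+|\nabla u_1|).
\]
As $M$ is arbitrary, \eqref{ell} gives $|G|\leq CL^{-2}$ on every such slab. Apply Lemma \ref{barrier} to $\pm cL^2G$ and $v=u_1$, with the origin at a maximum point of $u_1$ on the section at $x_0$. We obtain
\[
\Big|\frac{u_2}{u_1}-k(x-x_0)\Big|\leq CL^{-2}\qquad\text{for }|x-x_0|\leq1 .
\]
Thus there are $x_\pm=x_0\pm C/L$ such that $u_2>0$ on the whole section at $x_+$ and $u_2<0$ on the whole section at $x_-$.

By Courant's theorem the sets $\{u_2<0\}$ and $\{u_2>0\}$ are connected. Hence the first lies in $\{x<x_+\}$ and the second in $\{x>x_-\}$. By the maximum principle every interior zero of $u_2$ is in the closure of both sets. So the nodal set lies between $x_-$ and $x_+$.

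Finally, apply \eqref{slice} to the negative and positive parts of $u_2$. With Proposition \ref{upper} we get
\[
\max\big(\mu^-(x_+),\mu^+(x_-)\big)\leq\lambda_2\leq\mu_2+CL^{-3}.
\]
Lemma \ref{ode}(2) and the monotonicity of $\mu^\pm$ give $x_+\geq x_2-C$ and $x_-\leq x_2+C$. So $|x_0-x_2|\leq C$. The same lemma now gives $\lambda_2\geq\mu^-(x_+)\geq\mu_2-CL^{-3}$.
\end{proof}

\section{Examples}\label{secex}

Lemma \ref{axis}, applied separately for $\vartheta\leq\pi/4$ and $\vartheta\geq\pi/4$, gives the following criterion. \emph{A convex domain in $\R\times B_R$ is normalized if it contains a straight cylinder of length $3R$ over a section with eigenvalue $V_*$.}

\begin{remark}\label{sharp}
In \cite{GJ3}, Grieser and Jerison construct pairs of convex plane domains by attaching two different caps to an $N\times1$ rectangle. The two domains have the same height function. Their maxima, and their nodal lines, are a distance $c>0$ apart, and their low eigenvalues differ by at least $cN^{-3}$. Take their products with $(0,1)^{n-2}$. For large $N$ these are normalized and have the same $V$, and $L$ is comparable to $N$. So in every dimension the errors $L^{-3}$ in (a), and $O(1)$ in (b) and (c), have optimal order.
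\end{remark}

\begin{proof}[Proof of Theorem \ref{counter}]
We first construct a convex potential with the required behavior, and then realize it by a thin domain, as in \cite{FS,B1}. Let $B$ be the unit ball of $\R^k$, where $k=n-2\geq6$. For large $T$ set
\[
Z=(-T,T)\times B,\qquad r=T^{-3/10},\qquad s=r/T,\qquad U(x,y)=\max\big(|y|,\,s(x+T/2)\big).
\]
Let $u,\lambda$ be the Dirichlet ground state and eigenvalue of $-\Delta+U$ on $Z$. Let $\psi_x,V(x)$ be those of $-\Delta_y+U(x,\cdot)$ on $B$, and let $\phi,\mu$ be those of $-d^2/dx^2+V$. Scale so that $\|\psi_x\|=1$ and $\int u^2=\int\phi^2=T$. The function $u$ is radial in $y$ and is log-concave \cite{BL}.

The function $U-|y|$ lies between $0$ and $2r$ and is supported in $|y|\leq2r$. So the oscillation of $V$ is $O(r^{k+1})=o(T^{-2})$, and $\phi(T\xi)\to\cos(\pi\xi/2)$ in $C^2[-1,1]$. The maximum point of $\phi$ is thus $x_1=o(T)$, and $|(\log\phi)''|\leq CT^{-2}$ for $|x|\leq T/2$.

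The derivative $\partial_xU$ equals $s$ where $|y|<s(x+T/2)$ and vanishes elsewhere. By the Sobolev inequality, its product with a bounded function has norm at most
\begin{equation}\label{hm}
Csr^{(k+2)/2}\leq Csr^4=CT^{-5/2}\qquad\text{in }H^{-1}(B).
\end{equation}
From $(-\Delta_y+U-V)\dot\psi_x=(V'-\partial_xU)\psi_x$ and the spectral gap, $\|\dot\psi_x\|\leq CT^{-5/2}$. The test function $\phi\psi_x$ then gives $\lambda-\mu\leq CT^{-5}$. With $\rho=\|u(x,\cdot)\|$, the proof of \eqref{slice} shows that
\[
\int\Big\|\partial_xu-\frac{\rho'}\rho u\Big\|^2dx+\int\rho'^2+(V-\mu)\rho^2\leq(\lambda-\mu)T\leq CT^{-4}.
\]
The one dimensional gap is of order $T^{-2}$, so $\int(\rho-\phi)^2=o(T)$. The proof of \eqref{wr} also applies. It gives $\rho/\phi=1+o(1)$ and $\rho'/\rho=\phi'/\phi+O(T^{-4})$ for $|x|\leq T/2$.

Fix $|x_0|\leq T/4$, and put $z_0=(x_0,0)$, $g=(\log\phi)'(x_0)$ and $E=\partial_xu-gu$. By the preceding estimates, $E$ has $L^2$ norm at most $CT^{-2}$ on $\{|x-x_0|<1\}$. It solves
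\[
(-\Delta+U-\lambda)E=-u\,\partial_xU .
\]
Let $B'$ be a ball of small fixed radius about $z_0$. There the operator is coercive, its Green function is comparable to that of $-\Delta$, and $c\leq u\leq C$. Write $E=E'+E''$, where $E'$ solves the same equation in $B'$ with zero boundary values. Since $\partial_xU\geq0$, and $\partial_xU=s$ on $B(z_0,r/5)$,
\[
E'(z_0)\leq-csr^2=-cT^{-19/10}.
\]
By \eqref{hm}, $\|E'\|_{L^2(B')}\leq CT^{-5/2}$. So $E''$ solves the homogeneous equation and has $L^2$ norm $O(T^{-2})$, whence $|E''(z_0)|\leq CT^{-2}$. We conclude that
\[
\partial_x\log u(z_0)\leq g-cT^{-19/10}.
\]
For $x_0=x_1-c'T^{1/10}$ we have $g\leq Cc'T^{-19/10}$. If $c'$ is small, then $\partial_xu(z_0)<0$. As $\nabla_yu(z_0)=0$, log-concavity shows that all maximum points of $u$ lie in $\{x<x_1-c'T^{1/10}\}$.

Now fix $T$ and define
\[
\Omega^\eps=\{(x,y,t):(x,y)\in Z,\ |t|<h(x,y)/2\}\subset\R^n,\qquad h=\eps\Big(1-\frac{\eps^2U}{2\pi^2}\Big).
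\]
For small $\eps$ this is a convex subset of $\R\times B_2$. Its sections with $x<-T/2$ are equal and contain all the others, so it is normalized by the criterion above. We have $\pi^2/h^2=\pi^2/\eps^2+U+O(\eps^2)$ and $|\nabla h|/h=O(\eps^2)$. Slicing in $t$ gives a lower bound for $\lambda_1(\Omega^\eps)$, and the test function $u\,h^{-1/2}\cos(\pi t/h)$ gives an upper bound. Together they show that $\lambda_1(\Omega^\eps)-\pi^2/\eps^2\to\lambda$ as $\eps\to0$. The higher modes in $t$ cost an additional energy of order $\eps^{-2}$. So, in the variables $(x,y,t/\eps)$, a multiple of the first eigenfunction of $\Omega^\eps$ converges in $L^2$ to $u\cos(\pi t/\eps)$. These functions are log-concave. Hence the convergence is locally uniform, and their maximum points accumulate only at maximum points of the limit.

In the same way, the eigenvalues of the sections of $\Omega^\eps$, minus $\pi^2/\eps^2$, converge uniformly to $V$. So the maximum point of the associated function $\phi_1$ tends to $x_1$. For small $\eps$ the two maxima are therefore at least $c'T^{1/10}/2$ apart, while $R=2$. Since $T$ can be taken arbitrarily large, the theorem follows.
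\end{proof}

\end{document}
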